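\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Iso}{Iso}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Compact orbits in CAT(1) spaces]{Compact orbits in CAT(1) spaces of radius less than $\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every group of isometries of a finite-di\-men\-sional CAT(1)
space of radius less than $\pi$ has a precompact orbit. It follows that for
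a non-elementary action on a finite-dimensional CAT(0) space the Tits
boundary of a convex core is empty or has radius $\pi$.
\end{abstract}

\maketitle

\section{Introduction}
An isometric action on a CAT(0) space is \emph{non-elementary} if it fixes
no point at infinity. A \emph{convex core} of the action is a minimal
non-empty closed convex invariant subset. As Balser and Lytchak point out
in \cite{BL1}, the work of Kleiner and Leeb \cite{KL} implies that in a
symmetric space the Tits boundary of a convex core of a non-elementary
action is a spherical building. This led them to ask whether a group
preserving a closed convex subset $X$ of a spherical building has to fix a
point unless $X$ is a building, and they proved this for $\dim X\leq 2$.
For subcomplexes of thick buildings the statement is Tits' Center
Conjecture, established in \cite{MT,LR,RC}. The general case is known as
the strong Center Conjecture, see \cite{BMR}.

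A closed convex subset of a building fails to be a building exactly when
its radius is less than $\pi$ \cite{BL2}. So the question and the statement
about convex cores both make sense without any building. In this generality
they have been understood only as long as balls are convex: the isometry
group of a finite-dimensional CAT(1) space of radius at most $\frac\pi2$
has a fixed point (\cite[Prop.\ 1.4]{BL1}, and \cite{FNS} in the compact
case). The canonical fixed points at infinity in \cite{CM} and \cite{CL}
come from this result. Our main theorem covers all radii below $\pi$, in
all dimensions. Homology is taken with coefficients in $\mathbb Z/2$.

\begin{thm}\label{main}
Let $X$ be a CAT(1) space of finite dimension and let $\Gamma$ be a group
of isometries of $X$. Assume that $\rad(X)<\pi$ or, more generally, that the
ultrapower $X^\omega$ is acyclic. Then the set $X_c$ of points with
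precompact $\Gamma$-orbit is non-empty, closed, convex and acyclic.
\end{thm}

The space need not be locally compact and the group is arbitrary. For
convex cores the compact orbit can be removed from the statement, and we
obtain a version of the result of Kleiner and Leeb for general CAT(0)
spaces.

\begin{thm}\label{core}
Let $Y$ be a convex core of a non-elementary action of a group $\Gamma$ on
a complete CAT(0) space. Let $X$ be a non-empty closed convex
$\Gamma$-invariant subset of the Tits boundary $\partial Y$. If $X$ has
finite dimension, then $\rad(X)=\pi$ and $X^\omega$ is not acyclic.
\end{thm}

If the ambient space has finite dimension, then convex cores of
non-elementary actions exist and their boundaries have finite dimension
\cite[Prop.\ 1.8 and 2.1]{CL}. So, unless $\partial Y$ is empty, one may take
$X=\partial Y$. The result from \cite{BL1} quoted above gives only
$\rad(X)>\frac\pi2$. The value $\pi$ is the largest possible, and it is the
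one which characterizes buildings among their convex subsets.

\begin{cor}\label{euclid}
Let a group act non-elementarily on a finite product of complete Euclidean
buildings and symmetric spaces of non-compact type. Then the Tits boundary
of each convex core is empty or a spherical building.
\end{cor}

We record three further consequences of Theorem \ref{main}.

\begin{cor}\label{unitary}
Let $X$ and $\Gamma$ be as in Theorem \ref{main}. If $\Gamma$ has no
non-trivial finite-dimensional unitary representation, for instance if it
is finitely generated, infinite and simple, then $\Gamma$ has a fixed point,
and its fixed point set is acyclic.
\end{cor}

\begin{cor}\label{uniform}
Given $n$, $r<\pi$ and $\delta>0$, there is a number $m$ with the following
property. If $X$ is a CAT(1) space with $\dim X\leq n$ and $\rad(X)\leq r$,
then some orbit of $\Iso(X)$ is covered by $m$ balls of radius~$\delta$.
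\end{cor}

\begin{cor}\label{finite}
Let $\Gamma$ be a group of simplicial automorphisms of a spherical building,
preserving a non-empty closed convex subset $X$ which is not a building.
Then $\Gamma$ has a normal subgroup of finite index whose fixed point set in
$X$ is non-empty and is not a building.
\end{cor}

\begin{rem}
Theorem \ref{main} fails in infinite dimensions, as permutations of the
coordinates on the non-negative part of the Hilbert sphere show (compare
\cite[Ex.\ 3.1]{BL1}). The real line shows that it is not enough for $X$
itself to be contractible.

Under the assumption on $X^\omega$ the conclusion cannot be improved to a
fixed point, or even to a finite orbit. The groups $A_5$ and $SO(3)$ act
smoothly on closed discs without fixed points \cite{FR,Ol}. An invariant
Riemannian metric which is a product near the boundary becomes CAT(1) after
rescaling, and a compact space is its own ultrapower.
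\end{rem}

\begin{rem}
We do not know whether such examples exist with radius less than $\pi$. In
particular we do not settle the strong Center Conjecture. Corollary
\ref{finite} reduces it, for automorphisms of the building, to the case of
finite groups.
\end{rem}

Here is the idea of the proof when $\rad(X)<\pi$. Take many translates of a
point which is at distance at most $r<\pi$ from all others. By repeated
coning they span simplices of uniformly bounded complexity. Since the
dimension is finite, Radon's lemma forces some disjoint faces of these
simplices to meet. By Ramsey's theorem they meet in the same way along a
long subsequence, and then the meeting point hardly depends on the faces.
On the other hand, if no orbit is precompact, every compact set can be
moved off itself by a definite amount. Arranging the points in a tree of
such translates gives a contradiction.

The combination of Radon's lemma with Ramsey's theorem goes back to work on
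Helly numbers by Matou\v sek \cite{Ma} and by Goaoc, Pat\'ak, Pat\'akov\'a,
Tancer and Wagner \cite{GPPTW}. Moving sets off themselves is the subject
of Neumann's lemma, whose metric form is due to Conant and Hanson
\cite{CH}. Our tree is a finite analogue of the spread out trees used in
model theory \cite{KR,Han}. Averages of Busemann functions, which enter the
proof of Theorem \ref{core}, are familiar from \cite{AB}.

\section{Preliminaries}
\subsection{Notations}
The closed ball of radius $r$ around $x$ is $B_r(x)$. The radius of a metric
space is $\rad(X)=\inf_x\sup_y d(x,y)$. A subset is precompact if it is
totally bounded. We fix a non-principal ultrafilter $\omega$ on $\mathbb N$.

All chains and cochains have coefficients in $\mathbb Z/2$, and all chain
complexes are augmented. Thus the empty set has homology in degree $-1$, and
a space is \emph{acyclic} if it is non-empty and its reduced singular
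homology vanishes.

\subsection{CAT(1) spaces}
Our reference is \cite{BH}. CAT(1) spaces are assumed to be complete, and
we always replace their metric $d$ by $\min\{d,\pi\}$. In particular the
Tits boundary of a CAT(0) space carries the angle metric. A subset is convex
if it contains the geodesic between any two of its points at distance less
than $\pi$. Balls of radius less than $\frac\pi2$ are convex.

The ultrapower $X^\omega$ consists of all sequences in $X$, with the
distance $\lim_\omega d(x_i,y_i)$ and with sequences at distance zero
identified. It is again CAT(1). If $\rad(X)<\pi$, then some point of $X$ has
distance less than $\pi$ from all points of $X^\omega$, and $X^\omega$
contracts to this point along geodesics. So the second assumption in
Theorem \ref{main} is indeed weaker than the first.

The dimension of $X$ is the supremum of the covering dimensions of its
compact subsets \cite[Thm.\ A]{Kl}. An upper bound on the dimension passes
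to ultralimits \cite[L.\ 11.1]{Ly}.

\subsection{Euclidean cones}\label{cones}
The Euclidean cone $K=K(X)$ over a CAT(1) space is a complete CAT(0) space.
We view $X$ as its unit sphere. For $u=sx$ and $v=ty$ with $x,y\in X$ put
$|u|=s$ and $\la u,v\ra=st\cos d(x,y)$, so that
$$d_K(u,v)^2=|u|^2+|v|^2-2\la u,v\ra .$$
On $X$ we have $\frac2\pi d\leq d_K\leq d$. Let $u+v$ be twice the midpoint
$m$ of $u$ and $v$. The CAT(0) inequality
$$d_K(m,w)^2\leq\tfrac12d_K(u,w)^2+\tfrac12d_K(v,w)^2-\tfrac14d_K(u,v)^2$$
is an equality when $w$ is the tip. Subtracting this equality gives
\begin{equation}\label{concave}
\la u+v,w\ra\geq\la u,w\ra+\la v,w\ra .
\end{equation}

Let $(u_i)$ be a bounded sequence in $K$. The function
$f(w)=\lim_\omega d_K(w,u_i)^2$ inherits the strong convexity of squared
distance functions. Hence it has a unique minimum point $u$, the asymptotic
center of the sequence, and
\begin{equation}\label{variance}
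f(w)\geq f(u)+d_K(u,w)^2\qquad\text{for all }w\in K.
\end{equation}

\subsection{Radon's lemma}
The dimension enters the proof of Theorem \ref{main} only through the next
statement. The support of a singular chain is the union of the images of
its simplices.

\begin{lem}\label{radon}
Let $X$ be a CAT(1) space with $\dim X\leq n$ and let $Q$ be a set with
$2n+3$ elements. For each non-empty $I\subset Q$ let $\psi(I)$ be a singular
$(|I|-1)$-chain in $X$. Assume that $\psi(I)$ consists of an odd number of
points if $|I|=1$, and that
$\partial\psi(I)=\sum_{v\in I}\psi(I\setminus\{v\})$ if $|I|\geq2$. Then
there are disjoint $I,J\subset Q$ such that the supports of $\psi(I)$ and
$\psi(J)$ meet.
\end{lem}

\begin{proof}
For chains in $\mathbb R^d$ and $|Q|=d+2$ this is the homological Radon
lemma of \cite[Sect.\ 2]{GPPTW}. The union of all the supports is a compact
metric space of dimension at most $n$. By the theorem of Menger and
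N\"obeling it embeds into $\mathbb R^{2n+1}$.
\end{proof}

\section{Orbits in CAT(1) spaces}
In this section $\Gamma$ is a group of isometries of an arbitrary CAT(1)
space $X$.

\subsection{Almost compact orbits}
For a point $x$ let $\alpha(x)$ be the infimum of all $r$ such that finitely
many balls of radius $r$ cover $\Gamma x$. The function $\alpha$ is
invariant and $1$-Lipschitz, and $X_c$ is its zero set. We define a function
$\alpha_K$ on the cone $K$ in the same way. On $X$ we have
$\alpha_K\leq\alpha$, and the two functions have the same zeros.

\begin{lem}\label{convex}
The set $X_c$ is closed, convex and $\Gamma$-invariant.
\end{lem}

\begin{proof}
Only convexity needs an argument. Let $x,y\in X_c$ with $d(x,y)<\pi$. The
map $(u,v)\mapsto u+v$ is continuous and equivariant. So $sx+ty$ has a
precompact orbit for all $s,t\geq0$. These points fill the cone over the
geodesic $xy$.
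\end{proof}

An orbit which is almost precompact is close to a precompact one:

\begin{prop}\label{almost}
If $x\in X$ and $\alpha(x)<\frac1{200}$, then there is a point of $X_c$ at
distance less than $\frac14$ from $x$.
\end{prop}

\begin{proof}
Let $u\in K$ and $a=\alpha_K(u)>0$. We claim that there is a point $u'\in K$
with $d_K(u,u')\leq3a$ and $\alpha_K(u')\leq0.9a$.

Finitely many balls of radius $0.9a$ do not cover $\Gamma u$. So the orbit
contains a sequence $(u_i)$ with mutual distances greater than $0.9a$.
Finitely many balls of radius $1.5a$ do cover it. After passing to a
subsequence and applying an element of $\Gamma$, we may therefore assume
that all mutual distances are at most $3a$ and that $u_1=u$. Let
$f(w)=\lim_\omega d_K(w,u_i)^2$ and let $u'$ be the asymptotic center. By
\eqref{variance} we have $d_K(u,u')^2\leq f(u)\leq 9a^2$. At most one $u_i$
lies in $B_{0.45a}(u')$, so $f(u')\geq(0.45a)^2$.

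Let balls $B_r(w_1),\dots,B_r(w_m)$ cover $\Gamma u$, and let
$\gamma\in\Gamma$. One of these balls, say $B_r(w_j)$, contains
$\gamma u_i$ for $\omega$-almost all $i$. Then $f(\gamma^{-1}w_j)\leq r^2$,
and \eqref{variance} gives
$$d_K(\gamma u',w_j)^2\leq r^2-(0.45a)^2 .$$
Hence $\alpha_K(u')^2\leq a^2-(0.45a)^2\leq(0.9a)^2$, which proves the
claim.

Iterating the claim from $x$ we reach, possibly in the limit, a point
$u\in K$ with $\alpha_K(u)=0$ and $d_K(x,u)\leq30\,\alpha(x)<0.15$. Then $u$
is not the tip. Its direction $y\in X$ lies in $X_c$ and satisfies
$d(x,y)<\arcsin 0.15<\frac14$.
\end{proof}

\subsection{Separating finite sets}
The next lemma is a relative form of the metric Neumann lemma of \cite{CH}.
The proof follows B.~H.~Neumann's classical argument on coverings by cosets.

\begin{lem}\label{neumann}
Let $\eps,\eta>0$, and let $V\subset X_c$ and $A,B\subset X$ be finite sets.
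Assume that $\alpha(b)>2\eps$ for all $b\in B$. Then there is some
$\gamma\in\Gamma$ with $d(\gamma v,v)<\eta$ for all $v\in V$ and
$d(\gamma a,b)>\eps$ for all $a\in A$, $b\in B$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of elements which move each point of $V$ by less
than $\eta$. List the points of $V$ as a tuple. The orbit of this tuple is
precompact, so $\Gamma=E\Sigma$ for some finite set $E\subset\Gamma$.

If the lemma fails, then $\Sigma$ is covered by the finitely many sets
$S_{a,b}=\{\gamma: d(\gamma a,b)\leq\eps\}$. Hence we can write
$$\Gamma=E\,(S_1\cup\dots\cup S_m),$$
with $E$ finite and each $S_i$ of the form $S_{a,b}$. Choose such a
presentation with $m$ minimal. Clearly $m\geq1$. Let $S_1=S_{a,b}$. Since
$\alpha(b)>2\eps$, there is $g\in\Gamma$ with $d(gb,eb)>2\eps$ for all
$e\in E$. An element of $gS_1\cap eS_1$ would send $a$ to a point within
$\eps$ of both $gb$ and $eb$. So $gS_1$ is disjoint from $ES_1$, and
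therefore $S_1\subset g^{-1}E\,(S_2\cup\dots\cup S_m)$. It follows that
$$\Gamma=(E\cup Eg^{-1}E)\,(S_2\cup\dots\cup S_m),$$
contrary to the minimality of $m$.
\end{proof}

\section{Small chains}
\subsection{Straight simplices}\label{straight}
From now on a \emph{$k$-simplex} in a set is an ordered $(k+1)$-tuple of its
points, with repetitions allowed. The empty tuple is the only
$(-1)$-simplex. A \emph{$k$-chain} is a formal sum of $k$-simplices, and the
boundary of a simplex is the sum of the tuples obtained by deleting one
entry. Singular simplices and chains will always be called singular. The
\emph{length} of a chain is the number of its simplices, and its
\emph{vertices} are their entries. In a metric space the \emph{mesh} of a
chain is the largest diameter of its simplices.

A map $f$ between sets induces a chain map which does not increase lengths.
For two maps $f,g$ and a cycle $z$ we have $f(z)+g(z)=\partial Pz$, where
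\begin{equation}\label{prism}
P(v_0,\dots,v_k)=\sum_{j=0}^k\big(f(v_0),\dots,f(v_j),g(v_j),\dots,g(v_k)\big).
\end{equation}

Let $s=(x_0,\dots,x_k)$ be a simplex of diameter at most $\rho<\frac\pi2$ in
a CAT(1) space. Define the singular simplex $\st(s)$ inductively as the
geodesic cone over $\st(x_0,\dots,x_{k-1})$ with tip $x_k$. Its image lies
in every convex set containing the vertices, in particular in each ball
$B_\rho(x_j)$. The map $\st$ commutes with $\partial$.

Conversely, sending a singular simplex to the tuple of its vertices defines
a chain map $\ver$, and $\ver\circ\st$ is the identity. Let $c$ be a
singular cycle whose simplices have images of diameter less than
$\frac\pi4$. The geodesic homotopies from the simplices $\sigma$ of $c$ to
$\st(\ver\sigma)$ are compatible with faces, so $c$ is homologous to
$\st(\ver c)$. By barycentric subdivision, every homology class of a CAT(1)
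space is therefore represented by $\st(z)$ for a cycle $z$ of arbitrarily
small mesh.

\subsection{Fillings}
The assumption on the ultrapower is used in the following form.

\begin{lem}\label{fill}
Let $X$ be a CAT(1) space such that $X^\omega$ is acyclic. For all
$k\geq-1$, $m\in\mathbb N$ and $0<\rho<\frac12$ there is a number $m'$ such
that each $k$-cycle in $X$ of length at most $m$ and mesh at most $\rho$
bounds a chain of length at most $m'$ and mesh at most $3\rho$.
\end{lem}

\begin{proof}
The case $k=-1$ says that $X$ is not empty. Let $k\geq0$. If the lemma
fails, there are cycles $z_i$ of length at most $m$ and mesh at most $\rho$
such that $z_i$ bounds no chain of length at most $i$ and mesh at most
$3\rho$. Only finitely many combinatorial types occur. So there are a cycle
$z$ in a finite set $V$ and injective maps $f_i:V\to X$ with $z_i=f_i(z)$
for $\omega$-almost all $i$. Let $f:V\to X^\omega$ be the limit of the $f_i$.

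The cycle $f(z)$ has mesh at most $\rho$, and $y=\st f(z)$ bounds a singular
chain $c$ in $X^\omega$. Let $S$ be an iterated barycentric subdivision, and
let $T$ be the usual chain homotopy between $S$ and the identity, for which
$T\sigma$ is supported in the image of $\sigma$ \cite[Prop.\ 2.21]{Hat}.
Then $\partial(Sc+Ty)=y$. The simplices of $Ty$ have images of diameter at
most $2\rho$. If $S$ is fine enough, so do those of $Sc$. Thus
$c'=\ver(Sc+Ty)$ has mesh at most $2\rho$, and $\partial c'=f(z)$.

For each point $w$ which is a vertex of $c'$ or lies in $f(V)$, choose a
sequence $(g_i(w))$ representing $w$. For $\omega$-almost all $i$ the chain
$g_i(c')$ has mesh at most $3\rho$, and $g_i\circ f$ is at distance at most
$\rho$ from $f_i$. Add to $g_i(c')$ the chain $Pz$ which \eqref{prism}
assigns to these two maps. The sum has boundary $z_i$, mesh at most $3\rho$,
and length bounded independently of $i$. This is a contradiction.
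\end{proof}

\section{The Proof of the Main Theorem}
Let $\dim X=n$ and let $X^\omega$ be acyclic. In view of Lemma \ref{convex}
it remains to show that $X_c$ is acyclic, which includes that it is not
empty. We assume the contrary. Set
$$N=2n+3,\qquad\eps=\frac1{500},\qquad\rho=\frac\eps{8N},\qquad
\rho_j=4^{j-N}\rho\quad(0\leq j\leq N).$$
By Subsection \ref{straight} there are a degree $k\geq-1$, a singular
$k$-cocycle $\zeta$ on $X_c$, and a $k$-cycle $z$ in $X_c$ of mesh at most
$\rho_0$, such that $\zeta(\st z)=1$. If $X_c$ is empty, then $k=-1$ and $z$
is the empty tuple. The reader may wish to keep this case in mind.

Call a point \emph{far} if no point of $X_c$ is at distance less than
$\frac14$ from it. The set of far points is $\Gamma$-invariant. By
Proposition \ref{almost}, each far point $x$ satisfies $\alpha(x)>2\eps$.

\subsection{Systems of chains}
A \emph{flag} in a partially ordered set is a totally ordered subset.

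\begin{defn}
A \emph{system} on a finite partially ordered set assigns to each flag $I$
with $|I|\leq N$ a $(k+|I|)$-chain $\varphi(I)$ in $X$ of mesh at most
$\rho$, such that
$$\varphi(\emptyset)=z\qquad\text{and}\qquad
\partial\varphi(I)=\sum_{v\in I}\varphi(I\setminus\{v\}).$$
\end{defn}

\begin{lem}\label{meet}
Let $\varphi$ be a system and let $Q$ be a flag with $N$ elements. Then
there are disjoint non-empty $I,J\subset Q$, a far vertex $x$ of
$\varphi(I)$ and a far vertex $y$ of $\varphi(J)$ with $d(x,y)\leq2\rho$.
\end{lem}

\begin{proof}
Let $U$ be the open $\frac12$-neighborhood of $X_c$. Choose a map
$\pr:U\to X_c$, not necessarily continuous, which is the identity on $X_c$
and moves each point by less than $\frac12$. We consider only simplices of
diameter at most $\rho$. If such a simplex $s$ lies in $U$, then $\pr(s)$
has diameter at most $1+\rho<\frac\pi2$, and $\st(\pr s)$ is a singular
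simplex in the convex set $X_c$.

For a $k$-simplex $s$ put $\bar\zeta(s)=\zeta(\st(\pr s))$ if $s$ lies in
$U$, and $\bar\zeta(s)=0$ otherwise. Let $\theta=\bar\zeta\circ\partial$.
This is a $(k+1)$-cocycle. It vanishes on simplices in $U$, because $\zeta$
is a cocycle. For $m\geq k+1$ define the cap product
$$(x_0,\dots,x_m)\frown\theta=
\theta(x_0,\dots,x_{k+1})\cdot(x_{k+1},\dots,x_m).$$
As $\theta$ is a cocycle,
$\partial(s\frown\theta)=(\partial s)\frown\theta$ for $m\geq k+2$. If
$s\frown\theta\neq0$, then some vertex of $s$ lies outside $U$, and so all
vertices of $s$ are far.

For non-empty $I\subset Q$ set $\psi(I)=\st(\varphi(I)\frown\theta)$. This
is a singular $(|I|-1)$-chain, and the boundary formula of Lemma \ref{radon}
holds. If $|I|=1$, the number of points of $\psi(I)$ modulo $2$ is
$$\theta(\varphi(I))=\bar\zeta(z)=\zeta(\st z)=1 .$$
So the supports of $\psi(I)$ and $\psi(J)$ have a common point for some
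disjoint $I$ and $J$. This point is within $\rho$ of a far vertex of
$\varphi(I)$ and within $\rho$ of a far vertex of $\varphi(J)$.
\end{proof}

\subsection{A tree of translates}
We first fix some more constants. Let $m_0$ be the length of $z$. For
$1\leq j\leq N$ let $m_j$ be the number which Lemma \ref{fill} provides for
$(k+j-1)$-cycles of length at most $jm_{j-1}$ and mesh at most $\rho_{j-1}$.
Put
$$M=(k+N+1)\max_jm_j,\qquad \ell=2N^2+N .$$
By Ramsey's theorem there is a number $h$ with the following property. If
the $N$-element subsets of a set of size $h+1$ are colored with $3^NM^2$
colors, then some subset of size $\ell$ is \emph{homogeneous}, that is, all
its $N$-element subsets have the same color. Put
$$q=2^{h+1}+1,\qquad\eta=\frac{\rho_0}{2h}.$$

Let $T_l$ be the rooted tree with levels $0,\dots,l$ in which each node of
level less than $l$ has $q$ children. We order its nodes so that $v<w$ if
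$w$ is a descendant of $v$. Let $T(w)$ consist of $w$ and its descendants.
Given a system $\varphi$ on $T_l$, let $F(w)$ be the set of far vertices of
all the chains $\varphi(I)$ with $I\subset T(w)$.

\begin{lem}\label{tree}
For $0\leq l\leq h$ there is a system $\varphi$ on $T_l$ such that:
\begin{enumerate}
\item If $|I|=j\geq1$, then $\varphi(I)$ has length at most $m_j$ and mesh
at most $3\rho_{j-1}+2l\eta$.
\item If $w$ and $w'$ are different children of the same node, then
$d(x,x')>\eps$ for all $x\in F(w)$ and $x'\in F(w')$.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $3\rho_{j-1}+2l\eta\leq3\rho_{j-1}+\rho_0\leq\rho_j\leq\rho$. For
$l=0$ we only have to fill $z$, which is possible by Lemma \ref{fill}.

Let $\varphi$ be given on $T_l$, where $l<h$, and let $F$ be the finite set
of all far vertices of its chains. Apply Lemma \ref{neumann} repeatedly,
with $V$ the set of vertices of $z$, with $A=F$, and with $B$ the union of
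the translates of $F$ chosen so far. We obtain
$\gamma_1,\dots,\gamma_q\in\Gamma$ which move each vertex of $z$ by less
than $\eta$, such that points in different sets $\gamma_iF$ are at distance
greater than $\eps$.

Let $\tilde\gamma_i:X\to X$ be the map which fixes the vertices of $z$ and
agrees with $\gamma_i$ elsewhere. It satisfies $\tilde\gamma_i(z)=z$ and
increases distances by at most $2\eta$. The tree $T_{l+1}$ consists of a
root and $q$ copies of $T_l$, and a flag which does not contain the root
lies in one copy. To a flag $I$ in the $i$-th copy we assign the chain
$\tilde\gamma_i(\varphi(I))$. The boundary relations and (1) hold for these
flags. The vertices of $z$ are not far. So every far vertex of
$\tilde\gamma_i(\varphi(I))$ is the image under the isometry $\gamma_i$ of a
far vertex of $\varphi(I)$. Therefore (2) persists inside each copy, and it
holds for the children of the root by the choice of the $\gamma_i$.

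We call the new assignment $\varphi$ again and extend it to the flags $I$
containing the root by induction on $j=|I|$. The chain
$\sum_{v\in I}\varphi(I\setminus\{v\})$ is already defined. It is a cycle:
for $j=1$ it equals $z$, and for $j\geq2$ each term
$\varphi(I\setminus\{v,w\})$ occurs twice in its boundary. It has length at
most $jm_{j-1}$ and mesh at most $\rho_{j-1}$. Let $\varphi(I)$ be a filling
given by Lemma \ref{fill}. Then (1) holds, and (2) does not involve these
flags.
\end{proof}

\subsection{The contradiction}
Fix a system $\varphi$ on $T_h$ as in Lemma \ref{tree}. For each non-empty
flag $I$ with $|I|\leq N$, enumerate the far vertices of $\varphi(I)$ as
$x_1(I),x_2(I),\dots$. There are at most $M$ of them.

For a flag $Q=\{v_1<\dots<v_N\}$ and $A\subset\{1,\dots,N\}$ write
$Q_A=\{v_i:i\in A\}$. By Lemma \ref{meet} we can choose disjoint non-empty
sets $A,B\subset\{1,\dots,N\}$ and numbers $a,b\leq M$ with
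\begin{equation}\label{color}
d\big(x_a(Q_A),x_b(Q_B)\big)\leq2\rho .
\end{equation}
We call $(A,B,a,b)$ the color of $Q$. There are at most $3^NM^2$ colors.

Let $H=\{u_1<\dots<u_\ell\}$ be a homogeneous flag of color $(A,B,a,b)$, and
let $p=|A|$. Put
$$H^-=\{u_N,u_{2N},\dots,u_{pN}\},\qquad
H^+=\{u_{(N+1)N},\dots,u_{(N+p)N}\}.$$

\begin{lem}\label{constant}
The points $x_a(H^-)$ and $x_a(H^+)$ are defined, and their distance is at
most $\eps/2$.
\end{lem}

\begin{proof}
Consider the $p$-element subsets of $\{u_N,u_{2N},\dots,u_{2N^2}\}$. Let $I$
and $I'$ be two of them which, written in increasing order, differ only in
the $t$-th entry. The flag $H$ has at least $N-1$ further elements between
any two of the nodes $u_{iN}$, as well as before $u_N$ and after $u_{2N^2}$.
So we can complete $I$ and $I'$, by the same $N-p$ elements in the same
positions, to flags $Q,Q'\subset H$ with $Q_A=I$ and $Q'_A=I'$. Indeed, the
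elements required in the gap preceding the $t$-th entry can be placed at the
very beginning of that gap, and those required in the gap following it at
the very end.

Since $B$ is disjoint from $A$, we have $Q_B=Q'_B$. Applying \eqref{color}
to $Q$ and $Q'$ we see that $x_a(I)$ and $x_a(I')$ are defined and at
distance at most $4\rho$. We can pass from $H^-$ to $H^+$ in $p$ such steps,
changing the last entry first. Finally, $4p\rho\leq4N\rho=\eps/2$.
\end{proof}

\begin{lem}\label{fork}
There are homogeneous flags $H$ and $H'$ of size $\ell$, and different
children $w,w'$ of one node, such that $H$ and $H'$ have the same first
$N^2$ elements, while the other elements of $H$ lie in $T(w)$ and the other
elements of $H'$ lie in $T(w')$.
\end{lem}

\begin{proof}
Each of the $q^h$ leaves of $T_h$ lies in a unique maximal flag, which has
$h+1$ elements. Choose a homogeneous subset of size $\ell$ in this flag, and
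record the set of levels which it occupies. There are fewer than $q$ subsets
of $\{0,\dots,h\}$. So one set $\Lambda$ is recorded for more than $q^{h-1}$
leaves. Call these leaves marked.

Let $\lambda<h$ be the $N^2$-th element of $\Lambda$. Suppose that each node
of level $\lambda$ has at most one child $w$ for which $T(w)$ contains a
marked leaf. Then there are at most
$q^\lambda\cdot q^{h-\lambda-1}=q^{h-1}$ marked leaves, which is false. So
some node of level $\lambda$ has two such children $w$ and $w'$. Take for
$H$ and $H'$ the flags chosen for marked leaves in $T(w)$ and $T(w')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The flags $H$ and $H'$ from Lemma \ref{fork} share at least $N$ elements, so
they have the same color $(A,B,a,b)$. Since $p\leq N$, we also have
$H^-=(H')^-$. By Lemma \ref{constant},
$$d\big(x_a(H^+),x_a((H')^+)\big)\leq\eps .$$
But $H^+\subset T(w)$ and $(H')^+\subset T(w')$. Thus the two points lie in
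$F(w)$ and $F(w')$ respectively, contrary to Lemma \ref{tree}(2). Hence
$X_c$ is acyclic.
\end{proof}

\section{Applications}
\subsection{Convex cores}
Let $Y$ and $\Gamma$ be as in Theorem \ref{core}. The boundary $\partial Y$
is a complete CAT(1) space \cite[II.9.7 and II.9.13]{BH}. Let
$\xi\in\partial Y$ be a point whose orbit has compact closure $O$. The
closure of the image of $\Gamma$ in $\Iso(O)$ is a compact group acting
transitively on $O$. So there is an invariant probability measure $\mu_\xi$
whose support is $O$.

\begin{lem}\label{balanced}
For every $\xi'\in\partial Y$ we have
$\int\cos d(\eta,\xi')\,d\mu_\xi(\eta)=0$.
\end{lem}

\begin{proof}
Fix $o\in Y$, and let $b_\eta$ be the Busemann function of $\eta$ which
vanishes at $o$. Its value at a given point depends continuously on $\eta$
\cite[II.8.13]{BH}. The function $b=\int b_\eta\,d\mu_\xi(\eta)$ is convex
and $1$-Lipschitz. Integrating the identity
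$b_\eta(\gamma y)=b_{\gamma^{-1}\eta}(y)+b_\eta(\gamma o)$ gives
$$b(\gamma y)=b(y)+b(\gamma o)\qquad(\gamma\in\Gamma,\ y\in Y).$$

Suppose that $b$ is not invariant. Then $b(\gamma o)=-\kappa<0$ for some
$\gamma$. We have $b(\gamma^jo)=-j\kappa$ and
$d(o,\gamma^jo)\leq j\,d(o,\gamma o)$ for $j\geq1$. By convexity, the
maximal rate of decrease of $b$ is at least $\kappa/d(o,\gamma o)$ at every
point of $Y$. For a convex Lipschitz function with such a uniform positive
lower bound, all gradient curves converge to one and the same point of
$\partial Y$ \cite[Prop.\ 4.2]{CL}. Since $\Gamma$ preserves $b$ up to
additive constants, it fixes this point. This is impossible, as the action
is non-elementary.

So $b$ is invariant. Its sublevel sets are closed, convex and invariant, and
the minimality of $Y$ shows that $b$ is constant. Let $c$ be a ray
asymptotic to $\xi'$. By the first variation formula and \cite[II.9.8]{BH},
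the quotient $b_\eta(c(t))/t$ tends to $-\cos d(\eta,\xi')$ as $t\to\infty$.
The lemma follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
We show that $X_c$ is empty or a round sphere. In both cases it is not
acyclic. By Theorem \ref{main}, $X^\omega$ is then not acyclic, and so
$\rad(X)=\pi$.

Assume that $X_c\neq\emptyset$ and let $K$ be the cone over $X_c$. For
$\xi\in X_c$ the measure $\mu_\xi$ is supported in $X_c$, and by Lemma
\ref{balanced}
\begin{equation}\label{zero}
\int\la\eta,u\ra\,d\mu_\xi(\eta)=0\qquad\text{for all }u\in K .
\end{equation}
Given $u,v\in K$, the continuous function
$\eta\mapsto\la\eta,u+v\ra-\la\eta,u\ra-\la\eta,v\ra$ is non-negative by
\eqref{concave}, and its integral vanishes. So it vanishes at the point
$\xi$ of the support. As $\xi$ was arbitrary, the pairing on $K$ is additive
in each variable.

Consequently $u\mapsto\la u,\cdot\,\ra$ maps $K$ onto a convex cone in the
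vector space of functions on $K$. Its linear span $E$ consists of the
differences $u-v$. The pairing extends to a symmetric bilinear form on $E$,
and $\la u-v,u-v\ra=d_K(u,v)^2$. Thus the form is an inner product, and $K$
is isometric to a convex cone spanning $E$. Any $m$ linearly independent
vectors of $K$ span a spherical simplex of dimension $m-1$ in $X_c$. So $E$
has finite dimension, and the complete cone $K$ is closed in $E$.

If $K\neq E$, there is a non-zero vector $e=u-v$ with
$\la e,\cdot\,\ra\geq0$ on $K$. Since $K$ spans $E$, we have
$\la e,\xi\ra>0$ for some $\xi\in X_c$. Then
$\int\la e,\eta\ra\,d\mu_\xi(\eta)>0$, contrary to \eqref{zero}. Hence
$K=E$, and $X_c$ is the unit sphere of $E$.
\end{proof}

\subsection{Proofs of the corollaries}
We use the following part of \cite[Thm.\ 1.1]{BL2}. For a non-empty closed
convex subset of a spherical building it is equivalent to be a building, to
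have radius $\pi$, and to contain an antipode of each of its points. Recall
also that a spherical building is not acyclic.

\begin{proof}[Proof of Corollary \ref{euclid}]
The Tits boundary of the product is a spherical building, and the boundary
of a convex core is a closed convex subset of it. If this subset is not
empty, it has radius $\pi$ by Theorem \ref{core}, so it is a building.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unitary}]
Let $O$ be the closure of a precompact orbit. The closure of the image of
$\Gamma$ in $\Iso(O)$ is a compact group, and it is trivial by the theorem
of Peter and Weyl. So $X_c$ is the fixed point set of $\Gamma$. A finitely
generated infinite simple group satisfies the assumption because finitely
generated linear groups are residually finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{uniform}]
Otherwise there are spaces $X_i$ of dimension at most $n$ and radius at most
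$r$ in which no orbit of $\Iso(X_i)$ is covered by $i$ balls of radius
$\delta$. Their ultralimit $X$ has dimension at most $n$ and radius at most
$r$, and $\prod_i\Iso(X_i)$ acts on it. By Theorem \ref{main} the orbit of
some point $(x_i)$ is covered by finitely many balls of radius $\delta/2$,
with centers $(y_i^1),\dots,(y_i^m)$. For each $i\geq m$ there is
$\gamma_i\in\Iso(X_i)$ with $d(\gamma_ix_i,y_i^j)>\delta$ for all $j$. The
point $(\gamma_ix_i)$ of the orbit lies in none of the balls, a
contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
We have $\rad(X)<\pi$. So $X_c$ is an acyclic closed convex subset of the
building, and it contains a point $x$ without antipode in $X_c$. The points
of $\Gamma x$ have finitely many types, and the distances between points of
a given type take only finitely many values. Being precompact, $\Gamma x$ is
therefore finite. Let $\Gamma_0$ be the kernel of the action on $\Gamma x$.
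Its fixed point set in $X$ is closed and convex, contains $x$, and lies in
$X_c$. It contains no antipode of $x$, so it is not a building.
\end{proof}

\end{document}
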